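\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\scalar}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonlinear forward-reverse Brascamp-Lieb inequalities]{Forward-reverse Brascamp-Lieb inequalities also hold for nonlinear maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear versions of the forward-reverse Brascamp-Lieb inequalities, a family which contains the direct, reverse and inverse Brascamp-Lieb inequalities. For every datum with a finite constant, perturbing the linear maps by small differences of convex functions changes the optimal constant by a factor close to one. In particular, the local constant of a $C^{1,1}$ map is the constant of its differential. This was known for the direct inequality and $C^2$ maps, by a theorem of Bennett, Bez, Buschenhenke, Cowling and Flock. We also prove a global inequality, without any smallness or non-degeneracy hypothesis, in which the constant of the differential appears as a weight with the best possible exponent. Both results are obtained at a single point, where a difference of transport potentials is minimal.
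\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Given linear maps $L_j\colon\R^n\to\R^{n_j}$ and exponents $d_j>0$, the Brascamp-Lieb constant $\BL(L)$ is the least number such that
\[
\int_{\R^n}\prod_{j=1}^m g_j(L_jx)^{d_j}\,dx\le \BL(L)\prod_{j=1}^m\Big(\int_{\R^{n_j}} g_j\Big)^{d_j}
\]
for all non-negative integrable functions $g_j$. It can be computed on Gaussian functions \cite{BL,Lieb}. Problems in harmonic analysis and dispersive equations lead to similar integrals in which the maps are curved, and it was conjectured that the inequality survives locally. After work on Loomis-Whitney type data \cite{BCW,BHT}, and on general data with a loss of derivatives \cite{BBFL}, the conjecture was proved in a sharp form.

\begin{theorem}[\cite{BBBCF}]\label{th:BBBCF}
Let $B_j$ be $C^2$ submersions near $x_0\in\R^n$, and let $L_j=dB_j(x_0)$. For every $\varepsilon>0$ there is a neighborhood $U$ of $x_0$ such that for all non-negative integrable $g_j$,
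\[
\int_U\prod_{j=1}^m g_j(B_j(x))^{d_j}\,dx\le(1+\varepsilon)\,\BL(L)\prod_{j=1}^m\Big(\int g_j\Big)^{d_j}.
\]
\end{theorem}

The proof is an induction on scales, which relies on a quantitative form of Lieb's theorem. Less is known on large domains. The natural weight $\BL(dB(x))^{-1}$ does not give a global inequality for general smooth maps, since these may have arbitrarily large multiplicity \cite{BBG}. For algebraic maps there are global results with constants depending on the degree \cite{Zhang,Duncan}.

\medskip
The linear theory also contains inequalities in the opposite direction. Barthe's reverse inequality \cite{Barthe} extends the Pr\'ekopa-Leindler inequality and bounds the volume of sumsets from below. The inverse inequalities of Chen, Dafnis and Paouris \cite{CDP} and of Barthe and Wolff \cite{BW} involve exponents of both signs, and they include the sharp reverse Young inequality of \cite{BL}. Liu, Courtade, Cuff and Verd\'u \cite{LCCV} gathered the direct and the reverse inequality in one statement, called forward-reverse. Courtade and Liu \cite{CL} developed its structural theory and explained its equivalence with the inverse inequality without kernel.

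This raises two questions. Does Theorem~\ref{th:BBBCF} extend to the whole family? And is there an inequality which holds on a fixed domain for all smooth maps, however degenerate? The first one is the counterpart of the conjecture mentioned above, although we have not seen it printed as a conjecture. To our knowledge, no nonlinear reverse or inverse inequality was available for general data, even with a non-optimal constant. The closest results concern particular operations, such as geodesic interpolation on manifolds \cite{CMS} and multiplication near the identity of a compact Lie group \cite{Machado}; both use optimal transport. The present paper answers the two questions positively.

Our starting point is an idea of Barthe and Wolff \cite[Section 3.7]{BW}. They prove that a change of variables is onto by minimizing a difference of convex transport potentials, tilted by a linear form. At the minimum they get both a relation between gradients and an inequality between Hessians. We observe that one such point already carries the whole inequality. No change of variables is needed, and the curvature of the maps can then be absorbed by one more convex function.

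\subsection{Notation and main results}
Let $E_1,\ldots,E_k$ and $F_1,\ldots,F_m$ be non-trivial Euclidean spaces, each with its Lebesgue measure. Let $c_i,d_j>0$ satisfy the scaling condition
\begin{equation}\label{eq:scaling}
\sum_{i=1}^k c_i\dim E_i=\sum_{j=1}^m d_j\dim F_j=:N .
\end{equation}
We equip $E=\prod_iE_i$ and $F=\prod_jF_j$ with the weighted inner products
\[
\scalar{x,x'}=\sum_i c_i\scalar{x_i,x_i'},\qquad \scalar{y,y'}=\sum_j d_j\scalar{y_j,y_j'}.
\]
Norms, adjoints, gradients and Hessians on $E$ and $F$ refer to these. For tuples of non-negative functions $f=(f_i)$ and $g=(g_j)$ we write
\[
f^c(x)=\prod_i f_i(x_i)^{c_i},\qquad g^d(y)=\prod_j g_j(y_j)^{d_j},\qquad \Big(\int f\Big)^c=\prod_i\Big(\int f_i\Big)^{c_i},
\]
and similarly for $(\int g)^d$ and for tuples of numbers. A \emph{product domain} is a set $U=\prod_iU_i$, where each $U_i\subset E_i$ is non-empty, open and convex, possibly unbounded. \emph{Test functions} are Borel functions $f_i\colon U_i\to[0,\infty]$ and $g_j\colon F_j\to[0,\infty]$ with $\int g_j<\infty$. We agree that $0\cdot\infty=0$.

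For $B=(B_1,\ldots,B_m)\colon U\to F$, let $\FR(B,U)\in[0,\infty]$ be the least constant such that for all test functions,
\begin{equation}\label{eq:FR}
f^c\le g^d\circ B\ \text{ on }U\quad\Longrightarrow\quad \Big(\int f\Big)^c\le \FR(B,U)\Big(\int g\Big)^d .
\end{equation}
For a linear map $L$ we set $\FR(L)=\FR(L,E)$. The case $k=c_1=1$ is the direct inequality, and $m=d_1=1$ is Barthe's inequality. We recall the linear theory.

\begin{theorem}[\cite{LCCV,CL}]\label{th:linear}
The constant $\FR(L)$ is unchanged if the test functions are restricted to centered Gaussian functions. It is finite if and only if for all subspaces $T_i\subset E_i$,
\begin{equation}\label{eq:dim}
\sum_i c_i\dim T_i\le\sum_j d_j\dim L_j(T_1\times\cdots\times T_k).
\end{equation}
\end{theorem}

The nonlinear maps which we consider are the delta-convex maps of \cite{VZ}.

\begin{dfn}
A convex function $\omega\colon U\to\R$ is a \emph{control function} for $B\colon U\to F$ if $\omega+\scalar{\eta,B}$ is convex for every $\eta\in F$ with $|\eta|\le1$. The map $B$ is \emph{$\kappa$-controlled} if it is $\kappa$-Lipschitz and has a $\kappa$-Lipschitz control function.
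\end{dfn}

There are two basic examples. Suppose that the coordinates of $B$ in an orthonormal basis are $u_a-v_a$, with $u_a,v_a$ convex and $\lambda$-Lipschitz. Then $B$ is $(2\lambda\dim F)$-controlled, with $\omega=\sum_a(u_a+v_a)$. Suppose instead that $dB$ is $K$-Lipschitz, that $x_0\in U$ and that $|x-x_0|\le\delta$ on $U$. Then $B-dB(x_0)$ is $K\delta$-controlled, with $\omega(x)=K|x-x_0|^2/2$.

Here is our first main result. Throughout the paper, constants may depend on the exponents and on the dimensions.

\begin{theorem}\label{th:perturbation}
There exists $\theta\in(0,1]$ with the following property. For every linear map $L$ with $\FR(L)<\infty$ there are $C,\kappa_0>0$ such that, if $U$ is a product domain and $B-L$ is $\kappa$-controlled on $U$ with $\kappa\le\kappa_0$, then
\[
\FR(B,U)\le(1+C\kappa^\theta)\,\FR(L).
\]
\end{theorem}

The domain may be the whole space, and $B$ need not be differentiable everywhere. Neither case is covered by Theorem~\ref{th:BBBCF}, even for the direct inequality. For smooth maps we get the extension asked for in the first question.

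\begin{corollary}\label{cor:local}
Let $B$ be of class $C^{1,1}$ near $x_0\in E$, let $L=dB(x_0)$, and let $U_\delta$ be the product of the open balls of radius $\delta$ around the components of $x_0$. There is $C$ such that for all small $\delta$,
\[
\FR(L)\le\FR(B,U_\delta)\le(1+C\delta^\theta)\,\FR(L).
\]
\end{corollary}

The second main result has no smallness assumption and allows the differentials to degenerate. For a Lipschitz map $B$, let $\partial B(x)$ be its generalized Jacobian in the sense of Clarke \cite{Clarke}. This is the intersection, over $r>0$, of the closed convex hulls of the differentials of $B$ at points of the ball of radius $r$ around $x$. Put
\[
W_B(x)=\inf_{M\in\partial B(x)}\FR(M)^{-2}.
\]
When $B$ is $C^1$, this is simply $\FR(dB(x))^{-2}$.

\begin{theorem}\label{th:global}
Let $B$ be $\Lambda$-controlled on a product domain $U$, with $\Lambda>0$. If test functions satisfy $f^c\le W_B\cdot(g^d\circ B)$ on $U$, then
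\[
\Big(\int f\Big)^c\le(2\pi e)^{N/2}\Lambda^N\Big(\int g\Big)^d .
\]
\end{theorem}

This applies to every map which is $C^2$ near the closure of a bounded product domain. The power $2$ in the weight cannot be lowered, for any exponents which admit a linear inequality (Proposition~\ref{prop:power}). Both theorems use the following property of the linear constant. For the direct inequality, continuity was proved in \cite{BBCF} and H\"older continuity in \cite{BBBCF}.

\begin{theorem}\label{th:holder}
The function $L\mapsto\FR(L)^{-1}\in[0,\infty)$ is H\"older continuous on bounded sets of linear maps.
\end{theorem}

Section~\ref{sec:gauss} studies the Gaussian constant and proves Theorem~\ref{th:holder}. Section~\ref{sec:transport} contains the transport argument. It yields an upper bound which depends on a free choice of target densities, and two different choices give Theorems~\ref{th:perturbation} and~\ref{th:global} in Section~\ref{sec:proofs}. Section~\ref{sec:cases} spells out the nonlinear reverse and inverse inequalities, determines the local constant in the reverse Young inequality on Lie groups, and gives a finiteness criterion on compact manifolds. We do not treat Gaussian kernels, nor $C^1$ maps which have no control function.

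\section{The Gaussian constant}\label{sec:gauss}

\subsection{Calculations for Gaussian functions}
By a \emph{pair} $(A,A')$ we mean positive definite block diagonal operators $A=\bigoplus_iA_i$ on $E$ and $A'=\bigoplus_jA'_j$ on $F$. Set
\[
\Delta(A)=\prod_i(\det A_i)^{c_i},\qquad\Delta(A')=\prod_j(\det A'_j)^{d_j}.
\]
By \eqref{eq:scaling}, both expressions are homogeneous of degree $N$. The functions $f_i=e^{-\pi\scalar{A_i\cdot,\cdot}}$ and $g_j=e^{-\pi\scalar{A'_j\cdot,\cdot}}$ satisfy $f^c\le g^d\circ L$ exactly when $L^*A'L\le A$. In that case we call the pair \emph{admissible} for $L$. Writing $h(L)=\FR(L)^{-1}$, the first part of Theorem~\ref{th:linear} reads
\[
h(L)=\inf\Big\{\big(\Delta(A)/\Delta(A')\big)^{1/2};\ (A,A')\text{ admissible for }L\Big\}.
\]
In particular,
\begin{equation}\label{eq:det}
L^*A'L\le A\quad\Longrightarrow\quad h(L)^2\,\Delta(A')\le\Delta(A).
\end{equation}
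A pair is admissible if and only if $\|A'^{1/2}LA^{-1/2}\|\le1$. Multiplying $A$ by a scalar, we can therefore remove the constraint:
\begin{equation}\label{eq:J}
h(L)=\inf_{(A,A')}J(L;A,A'),\qquad J(L;A,A')=\|A'^{1/2}LA^{-1/2}\|^N\Big(\frac{\Delta(A)}{\Delta(A')}\Big)^{1/2}.
\end{equation}
The quantity $J$ does not change when $A$ or $A'$ is multiplied by a positive number. Note also that $h(tL)=t^Nh(L)$ for $t>0$, and $h(L)\le\|L\|^N$.

Concentrated Gaussian functions show that a nonlinear constant is never below the linearized one.

\begin{lemma}\label{lem:lower}
If $B\colon U\to F$ is differentiable at $x_0\in U$, then $\FR(B,U)\ge\FR(dB(x_0))$.
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and $B(0)=0$. Let $(A,A')$ be admissible for $dB(0)$ and let $\varepsilon>0$. On a small product neighborhood $\prod_iV_i$ of $0$ we have $|A'^{1/2}B(x)|\le(1+\varepsilon)|A^{1/2}x|$. Hence
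\[
f_i=e^{-\pi t^2(1+\varepsilon)^2\scalar{A_i\cdot,\cdot}}\mathbf 1_{V_i},\qquad g_j=e^{-\pi t^2\scalar{A'_j\cdot,\cdot}}
\]
satisfy the hypothesis in \eqref{eq:FR}. As $t\to\infty$, the ratio $(\int f)^c/(\int g)^d$ tends to $(1+\varepsilon)^{-N}(\Delta(A')/\Delta(A))^{1/2}$.
\end{proof}

\subsection{Near-minimizers of bounded eccentricity}
The infimum in \eqref{eq:J} need not be attained. The next proposition plays the role of the effective Lieb theorem of \cite{BBBCF}. That theorem is proved by expanding a determinant as a sum of exponentials. Here we have an operator norm instead, and we argue by shortening the gaps in the spectrum of a pair.

Let $\ell=\dim E+\dim F$. For $T\ge1$, let $\mathcal K_T$ be the compact set of pairs whose eigenvalues all lie in $[1,e^{2\ell T}]$, and let $h_T(L)=\min_{\mathcal K_T}J(L;\cdot,\cdot)$.

\begin{prop}\label{prop:effective}
There are $C,\gamma>0$ such that for all $L$ and all $T\ge1$,
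\[
h(L)\le h_T(L)\le h(L)+Ce^{-\gamma T}\|L\|^N .
\]
\end{prop}

\begin{proof}
By homogeneity we may assume that $\|L\|=1$. Fix a pair $(A,A')$, normalized so that $X=A'^{1/2}LA^{-1/2}$ has norm one. Choose orthonormal bases of $F$ and $E$ made of eigenvectors of $A'$ and $A$, each of them lying in one factor. Write $A'^{1/2}=\mathrm{diag}(e^{u_a})$ and $A^{1/2}=\mathrm{diag}(e^{v_b})$, and let $d(a)$ and $c(b)$ be the exponents of the corresponding factors. Then
\[
X_{ab}=e^{u_a-v_b}L_{ab},\qquad J(L;A,A')=\|X\|^N\exp\Big(\sum_bc(b)v_b-\sum_ad(a)u_a\Big).
\]
Any other choice $(u',v')$ of real numbers defines a new pair. We denote by $X'$ and $J'$ the corresponding matrix and value.

For sets $I$ of rows and $I'$ of columns, put $e(I,I')=\sum_{a\in I}d(a)-\sum_{b\in I'}c(b)$. Let $\gamma$ be the minimum of $1$ and of the positive values of $e$. It depends only on the exponents and the dimensions.

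Mark all the numbers $u_a$ and $v_b$ on the real line. A \emph{long gap} is an interval of length larger than $T$ between two consecutive marked points. To each long gap we attach the sets $I$ and $I'$ of those $a$ and $b$ for which $u_a$ and $v_b$ lie above it.

\smallskip
\emph{Case 1: $e(I,I')>0$ for some long gap.} Consider the block of $L$ with rows in $I$ and columns outside $I'$. Since $L_{ab}=e^{-u_a}X_{ab}e^{v_b}$ and $\|X\|=1$, this block has norm at most $e^{-T}$. Take $u'=T\mathbf 1_I$ and $v'=T\mathbf 1_{I'}$, which gives a pair in $\mathcal K_T$. The matrix $X'$ is obtained from $L$ by multiplying this block by $e^T$ and the opposite block by $e^{-T}$. Each of its four blocks has norm at most one, so $\|X'\|\le2$ and
\[
J'\le2^Ne^{-Te(I,I')}\le2^Ne^{-\gamma T}.
\]

\emph{Case 2: $e(I,I')\le0$ for all long gaps.} We shorten every long gap to length $T$. For a marked point $t$, let $s(t)$ be the sum of $|G|-T$ over the long gaps $G$ below $t$. Set $u'_a=u_a-s(u_a)$ and $v'_b=v_b-s(v_b)$. This adds $\sum_G(|G|-T)\,e(I,I')\le0$ to $\sum_b c(b)v_b-\sum_a d(a)u_a$.

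We compare $X'_{ab}=X_{ab}\,e^{-(s(u_a)-s(v_b))}$ with $Y_{ab}=X_{ab}\,e^{-|s(u_a)-s(v_b)|}$. The formula
\[
e^{-|t|}=\int_\R\frac{e^{\mathrm itz}}{\pi(1+z^2)}\,dz
\]
shows that $Y$ is an average of matrices $D_1XD_2$ with $D_1,D_2$ diagonal and unitary. Hence $\|Y\|\le1$. The entries $X'_{ab}$ and $Y_{ab}$ differ only if $s(u_a)<s(v_b)$. Then a long gap separates $u_a$ from $v_b$, so $u'_a-v'_b\le-T$ and
\[
|X'_{ab}-Y_{ab}|\le|X'_{ab}|\le e^{-T}|L_{ab}|\le e^{-T}.
\]
It follows that $\|X'\|\le1+\ell e^{-T}$ and $J'\le(1+\ell e^{-T})^NJ(L;A,A')$. The new marked points lie in an interval of length $\ell T$. Subtracting a common constant from them leaves $J'$ unchanged and brings the pair into $\mathcal K_T$.

\smallskip
Taking the infimum over $(A,A')$ gives
\[
h_T(L)\le\max\big\{2^Ne^{-\gamma T},\,(1+\ell e^{-T})^Nh(L)\big\}.
\]
Since $h(L)\le1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:holder}]
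By homogeneity it is enough to consider $\|L\|,\|M\|\le1$. Let $\nu=\min(N,1)$. On $\mathcal K_T$ we have $\|A'^{1/2}\|\le e^{\ell T}$, $\|A^{-1/2}\|\le1$ and $\Delta(A)/\Delta(A')\le e^{2N\ell T}$. Thus $|h_T(L)-h_T(M)|\le e^{C_1T}\|L-M\|^\nu$ for some constant $C_1$, and
\[
|h(L)-h(M)|\le Ce^{-\gamma T}+e^{C_1T}\|L-M\|^\nu .
\]
For small $\|L-M\|$, choose $T$ such that $e^{C_1T}=\|L-M\|^{-\nu/2}$.
\end{proof}

\begin{corollary}\label{cor:near}
Let $h(L)>0$. There is $C$, depending on $L$, such that for every $T\ge1$ some admissible pair satisfies
\[
\Big(\frac{\Delta(A)}{\Delta(A')}\Big)^{1/2}\le(1+Ce^{-\gamma T})\,h(L),\qquad \|A'^{1/2}\|\,\|A^{-1/2}\|\le Ce^{2\ell T}.
\]
\end{corollary}

\begin{proof}
Take a pair which realizes $h_T(L)$, and let $t=\|A'^{1/2}LA^{-1/2}\|$. Then $t\ge e^{-\ell T}\|L\|>0$, and the pair $(t^2A,A')$ has the required properties.
\end{proof}

\section{The transport estimate}\label{sec:transport}

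\subsection{Statement and strategy}
We fix two families of target densities. For each $i$, let $\rho_i$ be a centered Gaussian probability density on $E_i$. For each $j$, let $\Omega_j\subset F_j$ be a bounded open convex set, and let $\sigma_j$ be a positive smooth function on $F_j$ with $\int_{\Omega_j}\sigma_j=1$. Put $\Omega=\prod_j\Omega_j$ and $R=\sup_{\eta\in\Omega}|\eta|$.

\begin{theorem}\label{th:master}
Let $B\colon U\to F$ be a Lipschitz map which has a $\kappa$-Lipschitz control function. Let $\mathcal M$ be a compact set of linear maps containing $\partial B(x)$ for all $x\in U$, and define
\[
\Gamma=\max\Big\{\frac{\sigma^d(\eta)}{\rho^c(M^*\eta+z)};\ \eta\in\cl\Omega,\ M\in\mathcal M,\ |z|\le\kappa R\Big\}.
\]
If test functions satisfy $f^c\le W_B\cdot(g^d\circ B)$ on $U$, then $(\int f)^c\le\Gamma\,(\int g)^d$.
\end{theorem}

We transport $f_i$ to $\rho_i$ and $g_j$ to $\sigma_j\mathbf 1_{\Omega_j}$ by gradients of convex functions $\varphi_i$ and $\psi_j$, and we minimize
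\[
\sum_ic_i\varphi_i(x_i)-\sum_jd_j\psi_j(B_j(x))-R\,\omega(x),
\]
where $\omega$ is the control function. The second derivative of $B$ enters the Hessian of this function only through its inner product with $(\nabla\psi_j)_j$. That vector has norm at most $R$, so the term $R\omega$ compensates for it. The only cost is an error of size $\kappa R$ in the relation between the gradients. We first carry this out for regular data, and then pass to the limit.

\subsection{Optimal transport maps}
The following statement combines the Brenier-McCann theorem with Caffarelli's regularity theory \cite{Caffarelli}. See \cite[Theorem 1.3]{ADM}, and the last corollary of \cite[Section 3.4]{BW} for this exact form.

\begin{theorem}\label{th:OT}
Let $\alpha$ be a positive, locally H\"older probability density on $\R^n$. Let $V\subset\R^n$ be bounded, open and convex, and let $\beta$ be a probability density on $V$ which is locally H\"older, bounded and bounded away from zero. Then there is a convex function $\chi\in C^2(\R^n)$ with the following properties.
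\begin{enumerate}
\item[(i)] $\Hess\chi>0$, $\nabla\chi(\R^n)=V$, and $\alpha=\beta(\nabla\chi)\det\Hess\chi$ on $\R^n$.
\item[(ii)] The Legendre transform $\chi^*$ is $C^2$ on $V$, where $\Hess\chi^*>0$ and $\beta=\alpha(\nabla\chi^*)\det\Hess\chi^*$. It has no subgradient at any point outside $V$.
\end{enumerate}
\end{theorem}

The function $\chi^*$ is lower semi-continuous, and it equals $+\infty$ outside $\cl V$.

\subsection{The contact point}

\begin{lemma}\label{lem:contact}
Let $V=\prod_iV_i$ be a bounded product domain. Let $B$ and a control function $\omega$ for $B$ be smooth on a convex neighborhood of $\cl V$. Let $f_i$ be Lipschitz and bounded away from zero on $V_i$, with $a_i=\int_{V_i}f_i$. Let $g_j$ be positive and Lipschitz on $F_j$, with $b_j=\int g_j<\infty$. Then for every $s>0$ there exist $x\in V$, $\eta\in\Omega$ and $D\ge s^N$ such that
\begin{equation}\label{eq:contact}
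f^c(x)=a^c\rho^c(\xi)\,D,\qquad h(M)^2\,g^d(B(x))\le b^d\sigma^d(\eta)\,D,
\end{equation}
where $M=dB(x)$ and $\xi=M^*\eta+R\nabla\omega(x)+sx$.
\end{lemma}

\begin{proof}
Let $\varphi_i$ be the function $\chi^*$ of Theorem~\ref{th:OT} for $\alpha=\rho_i$ and $\beta=f_i/a_i$ on $V_i$. Let $\psi_j$ be the function $\chi$ for $\alpha=g_j/b_j$ and $\beta=\sigma_j$ on $\Omega_j$. Set
\[
\varphi(x)=\sum_ic_i\varphi_i(x_i),\qquad\psi(y)=\sum_jd_j\psi_j(y_j).
\]
Thanks to the weights in the inner products, $\nabla\varphi=(\nabla\varphi_i)_i$ and $\Hess\varphi=\bigoplus_i\Hess\varphi_i$, and likewise for $\psi$. Multiplying the Monge-Amp\`ere equations, raised to the powers $c_i$ and $d_j$, gives
\begin{equation}\label{eq:MA}
f^c=a^c\rho^c(\nabla\varphi)\,\Delta(\Hess\varphi)\ \text{ on }V,\qquad g^d=b^d\sigma^d(\nabla\psi)\,\Delta(\Hess\psi)\ \text{ on }F.
\end{equation}

The function $\Psi=\psi\circ B+R\omega+\frac s2|\cdot|^2$ is $C^2$ near $\cl V$. Hence $\varphi-\Psi$ is lower semi-continuous on the compact set $\cl V$, and it attains its minimum at some point $x$, with $\varphi(x)<\infty$.

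Let us check that $x\in V$. Fix $i$ and $z_i\in\cl V_i$. Let $v\in E$ have $i$-th component $z_i-x_i$ and all other components zero. For $0<t<1$, convexity and minimality yield
\[
c_it\big(\varphi_i(z_i)-\varphi_i(x_i)\big)\ge\varphi(x+tv)-\varphi(x)\ge\Psi(x+tv)-\Psi(x).
\]
Dividing by $t$ and letting $t\to0$, we see that the $i$-th component of $\nabla\Psi(x)$ is a subgradient of $\varphi_i$ at $x_i$. By Theorem~\ref{th:OT}(ii), $x_i\in V_i$.

Put $\eta=\nabla\psi(B(x))\in\Omega$, $A=\Hess\varphi(x)$ and $A'=\Hess\psi(B(x))$. The first order condition at $x$ is $\nabla\varphi(x)=\xi$. The second order condition is
\[
A\ge M^*A'M+\Hess\big(\scalar{\eta,B}+R\omega\big)(x)+s\,\Id,
\]
where $\eta$ is kept fixed in the middle term. This term is positive semi-definite, because $|\eta|\le R$ and $\omega$ is a control function. So $A\ge s\,\Id$ and $A\ge M^*A'M$. The number $D=\Delta(A)$ is therefore at least $s^N$, and $h(M)^2\Delta(A')\le D$ by \eqref{eq:det}. Together with \eqref{eq:MA}, this gives \eqref{eq:contact}.
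\end{proof}

\subsection{Approximation argument}

\begin{proof}[Proof of Theorem~\ref{th:master}]
We may assume that $\int f_i>0$ for all $i$. We use the regularity of Lebesgue measure in two ways. First, $\int f_i$ is the supremum of the integrals of bounded, upper semi-continuous functions $0\le\tilde f_i\le f_i$ with compact support in $U_i$. Second, $\int g_j$ is the infimum of the integrals of lower semi-continuous functions $\tilde g_j\ge g_j$ with values in $(0,\infty]$. Fix such functions, with $a_i=\int\tilde f_i>0$ and $b_j=\int\tilde g_j<\infty$. It is enough to prove that $a^c\le\Gamma b^d$.

Choose bounded open convex sets $V_i$ containing the support of $\tilde f_i$, with $\cl V_i\subset U_i$, and let $V=\prod_iV_i$. Define
\[
f_{i,n}(x)=\frac1n+\sup_z\big(\tilde f_i(z)-n|x-z|\big),\qquad g_{j,n}(y)=\inf_z\big(\tilde g_j(z)+n|y-z|\big).
\]
These functions are positive and Lipschitz. As $n\to\infty$, $f_{i,n}$ decreases to $\tilde f_i$ and $g_{j,n}$ increases to $\tilde g_j$. In particular $\int_{V_i}f_{i,n}\ge a_i$ and $\int g_{j,n}\le b_j$. By monotonicity in $n$ and continuity, whenever $x_n\to x$ and $y_n\to y$,
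\begin{equation}\label{eq:semi}
\limsup_nf_n^c(x_n)\le\tilde f^c(x),\qquad\liminf_ng_n^d(y_n)\ge\tilde g^d(y).
\end{equation}

Let $\omega$ be a $\kappa$-Lipschitz control function for $B$. Let $B_n$ and $\omega_n$ be the convolutions of $B$ and $\omega$ with the same smooth probability density, supported in the ball of radius $1/n$. For large $n$ they are smooth near $\cl V$, $\omega_n$ is a control function for $B_n$, and $|\nabla\omega_n|\le\kappa$. Also $B_n\to B$ uniformly on $\cl V$.

Fix $s>0$ and apply Lemma~\ref{lem:contact} to $B_n,\omega_n,f_n,g_n$. We obtain $x_n,\eta_n,D_n,M_n,\xi_n$ such that
\begin{equation}\label{eq:n}
f_n^c(x_n)\ge a^c\rho^c(\xi_n)D_n,\qquad h(M_n)^2g_n^d(B_n(x_n))\le b^d\sigma^d(\eta_n)D_n,\qquad D_n\ge s^N.
\end{equation}
Along a subsequence, $(x_n,\eta_n,M_n,\xi_n)$ converges to some $(x,\eta,M,\xi)$, with $x\in\cl V\subset U$ and $\eta\in\cl\Omega$. Each $M_n$ is an average of differentials of $B$ near $x_n$, so $M\in\partial B(x)$. Moreover
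\begin{equation}\label{eq:xi}
|\xi-M^*\eta|\le\kappa R+s\sup_{x'\in V}|x'| .
\end{equation}

From \eqref{eq:semi} and \eqref{eq:n} we get $\tilde f^c(x)\ge a^c\rho^c(\xi)s^N>0$. The hypothesis of the theorem at the point $x$ then shows that $h(M)^2\ge W_B(x)>0$, and that
\[
\tilde f^c(x)\le h(M)^2\,\tilde g^d(B(x)).
\]
By Theorem~\ref{th:holder}, $h(M_n)\to h(M)$. Dividing the first two inequalities in \eqref{eq:n} and using \eqref{eq:semi} again, we find
\[
\frac{a^c\rho^c(\xi)}{b^d\sigma^d(\eta)}\le\limsup_n\frac{f_n^c(x_n)}{h(M_n)^2\,g_n^d(B_n(x_n))}\le1 .
\]
Now let $s\to0$. By \eqref{eq:xi} and compactness, $a^c\le\Gamma b^d$.
\end{proof}

\section{Proofs of Theorems \ref{th:perturbation} and \ref{th:global}}\label{sec:proofs}

\subsection{Small perturbations}

\begin{proof}[Proof of Theorem~\ref{th:perturbation}]
We may assume that $\kappa>0$. Below, $C$ denotes constants which may depend on $L$. Let $\mathcal M$ be the closed ball of radius $\kappa$ around $L$. It contains every $\partial B(x)$, and a control function for $B-L$ is also one for $B$. By Theorem~\ref{th:holder} there is $\theta_1>0$, independent of $L$, such that for small $\kappa$
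\[
W_B\ge w:=(1-C\kappa^{\theta_1})\,h(L)^2>0\quad\text{on }U.
\]
If $f^c\le g^d\circ B$, then Theorem~\ref{th:master} applies once $f_1$ is multiplied by $w^{1/c_1}$. Thus
\begin{equation}\label{eq:Gw}
\FR(B,U)\le\Gamma/w
\end{equation}
for every choice of targets.

Let $(A,A')$ be admissible for $L$, let $\tau=\|A'^{1/2}\|\,\|A^{-1/2}\|$, and let $r\ge1$. We choose
\begin{gather*}
\rho_i(\xi_i)=(\det A_i)^{-1/2}e^{-\pi\scalar{A_i^{-1}\xi_i,\xi_i}},\qquad
\sigma_j(\eta_j)=\lambda_j(\det A'_j)^{-1/2}e^{-\pi\scalar{A_j'^{-1}\eta_j,\eta_j}},\\
\Omega_j=\big\{\eta_j\in F_j;\ \scalar{A_j'^{-1}\eta_j,\eta_j}<r^2\big\}.
\end{gather*}
The normalizing factors satisfy $1/\lambda_j=\int_{|y|<r}e^{-\pi|y|^2}dy$, so that $\lambda^d\le1+Ce^{-r^2}$. For all $\xi$ and $\eta$,
\[
\frac{\sigma^d(\eta)}{\rho^c(\xi)}=\lambda^d\Big(\frac{\Delta(A)}{\Delta(A')}\Big)^{1/2}\exp\big(\pi|A^{-1/2}\xi|^2-\pi|A'^{-1/2}\eta|^2\big).
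\]
Put $r_1=r(\sum_jd_j)^{1/2}$. On $\cl\Omega$ we have $|A'^{-1/2}\eta|\le r_1$, and therefore $R\le\|A'^{1/2}\|\,r_1$. Let $\xi=M^*\eta+z$ be as in the definition of $\Gamma$. Then $|\xi-L^*\eta|\le2\kappa R$. Admissibility means that $\|A^{-1/2}L^*A'^{1/2}\|\le1$, so
\[
|A^{-1/2}\xi|\le|A'^{-1/2}\eta|+2\kappa\tau r_1 .
\]
Consequently,
\[
\Gamma\le(1+Ce^{-r^2})\Big(\frac{\Delta(A)}{\Delta(A')}\Big)^{1/2}\exp\big(4\pi r_1^2\,\kappa\tau(1+\kappa\tau)\big).
\]
Take $r^2=\log(1/\kappa)$, and take the pair given by Corollary~\ref{cor:near} for $e^{2\ell T}=\kappa^{-1/2}$. Then $\kappa\tau\le C\sqrt\kappa$, and for small $\kappa$
\[
\Gamma\le\big(1+C\kappa^{\gamma/(4\ell)}+C\sqrt\kappa\log(1/\kappa)\big)\,h(L).
\]
We conclude by \eqref{eq:Gw}.
\end{proof}

Corollary~\ref{cor:local} follows from this and from Lemma~\ref{lem:lower}, since $B-L$ is $O(\delta)$-controlled on $U_\delta$.

\begin{remark}
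Theorem~\ref{th:linear} was used only to identify $1/h(L)$ with $\FR(L)$. If $h$ is defined by \eqref{eq:J}, the above argument with $B=L$ gives one more proof of this identity.
\end{remark}

\subsection{The global inequality}

\begin{proof}[Proof of Theorem~\ref{th:global}]
Let $\Omega_j=(-1,1)^{\dim F_j}$ in orthonormal coordinates of $F_j$, and let $\sigma_j=2^{-\dim F_j}$. Then $R=\sqrt N$ and $\sigma^d=2^{-N}$. We apply Theorem~\ref{th:master} with $\kappa=\Lambda$ and $\mathcal M=\{M;\,\|M\|\le\Lambda\}$. The vectors $\xi=M^*\eta+z$ in the definition of $\Gamma$ satisfy $|\xi|\le2\Lambda\sqrt N$. Let $\rho_i$ be the Gaussian density with covariance $4\Lambda^2\Id$. For such $\xi$,
\[
\rho^c(\xi)=(8\pi\Lambda^2)^{-N/2}e^{-|\xi|^2/(8\Lambda^2)}\ge(8\pi e\Lambda^2)^{-N/2}.
\]
Hence $\Gamma\le2^{-N}(8\pi e\Lambda^2)^{N/2}=(2\pi e)^{N/2}\Lambda^N$.
\end{proof}

\subsection{Optimality of the weight}

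\begin{prop}\label{prop:power}
Assume that $\FR(L)<\infty$ for some linear map $L$, and let $0\le s<2$. There are a bounded product domain $U$ and a number $\Lambda$ such that $(\int f)^c/(\int g)^d$ is unbounded over smooth $\Lambda$-controlled maps $B$ and test functions with $f^c\le\FR(dB)^{-s}\,(g^d\circ B)$.
\end{prop}

\begin{proof}
Identify $E_i$ with $\R^{n_i}$ and let $U_i=(0,1)^{n_i}$. Let $\beta\colon E\to F$ be smooth, $1$-periodic in every coordinate, and equal to $L$ on a small product neighborhood $\prod_iV_i$ of $0$. For $1/t\in\mathbb N$, set $B(x)=t^2\beta(x/t)$. The first and second derivatives of $B$ are bounded uniformly in $t$. So $B$ is $\Lambda$-controlled on $U$, for some $\Lambda$ independent of $t$.

The set $S_i=U_i\cap t(V_i+\mathbb Z^{n_i})$ has the same volume as $V_i$. On $S=\prod_iS_i$ we have $dB=tL$. Let $f_i$ be constant multiples of $\mathbf 1_{S_i}$, chosen so that $f^c=t^{sN}\FR(L)^{-s}\mathbf 1_S$. Let $g_j$ be the indicator function of a ball of radius $Ct^2$ containing the range of $B_j$. The pointwise condition holds, and $(\int f)^c/(\int g)^d$ is a positive constant times $t^{(s-2)N}$. This tends to infinity as $t\to0$.
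\end{proof}

\section{Particular cases and applications}\label{sec:cases}

\subsection{Direct and reverse inequalities}
For $k=c_1=1$, Theorem~\ref{th:global} takes the following form.

\begin{corollary}\label{cor:direct}
Let $U\subset\R^n$ be open and convex, let $n=\sum_jd_j\dim F_j$, and let $B$ be $\Lambda$-controlled on $U$. For all non-negative integrable Borel functions $g_j$,
\[
\int_U\frac{\prod_jg_j(B_j(x))^{d_j}}{\BL(dB(x))^2}\,dx\le(2\pi e)^{n/2}\Lambda^n\prod_j\Big(\int g_j\Big)^{d_j}.
\]
\end{corollary}

\begin{proof}
Each coordinate of $B$ is a difference of two convex functions. A convex function is differentiable almost everywhere, and at every point of differentiability it is the limit of the subgradients at nearby points which gives the gradient \cite[Sections 24 and 25]{Rockafellar}. Hence $\partial B(x)=\{dB(x)\}$ on a Borel set of full measure. Apply Theorem~\ref{th:global} to the integrand, restricted to this set.
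\end{proof}

Compared with the algebraic inequality of \cite{Duncan}, the weight is squared and no bound on a degree is required. For instance, if the coordinates of $B$ are convex functions, the constant depends only on their Lipschitz constants.

For $m=d_1=1$ we get a nonlinear form of Barthe's inequality. Under the hypotheses of Theorem~\ref{th:perturbation},
\[
\int_F^*\ \sup_{x\in U,\ B(x)=y}\ \prod_if_i(x_i)^{c_i}\,dy\ge\frac{1}{(1+C\kappa^\theta)\FR(L)}\prod_i\Big(\int_{U_i}f_i\Big)^{c_i},
\]
where the star denotes the outer integral. As an example, let $u_1,\ldots,u_k\in\R^n$ be unit vectors with $\sum_ic_iu_i\otimes u_i=\Id$. The map $Lt=\sum_ic_it_iu_i$ has $\FR(L)=1$ by \cite{Barthe}. So for every $\kappa$-controlled map $P\colon\R^k\to\R^n$ with $\kappa$ small, and all compact sets $S_i\subset\R$,
\[
\mathrm{vol}_n\Big\{\sum_ic_it_iu_i+P(t);\ t\in S_1\times\cdots\times S_k\Big\}\ge(1-C\kappa^\theta)\prod_i\mathrm{vol}_1(S_i)^{c_i}.
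\]

\subsection{Inverse inequalities}
In this subsection we use the notation of \cite{BW}. Let $H,H_1,\ldots,H_m$ be Euclidean spaces. Let $c_1,\ldots,c_{m^+}>0>c_{m^++1},\ldots,c_m$ satisfy $\dim H=\sum_lc_l\dim H_l$. Let $L_l\colon H\to H_l$ be linear maps such that $L_+=(L_1,\ldots,L_{m^+})$ is bijective. We consider Borel functions $f_l\colon H_l\to[0,\infty)$ with positive finite integrals, which are everywhere positive for $l>m^+$. Let $I_0$ be the largest constant such that, for all of them,
\[
\int_H\prod_lf_l(L_lx)^{c_l}\,dx\ge I_0\prod_l\Big(\int f_l\Big)^{c_l}.
\]
The cases where $I_0>0$ are characterized in \cite[Theorem 1.5]{BW}.

\begin{corollary}\label{cor:inverse}
Assume that $I_0>0$. Let $B_l$ be $C^{1,1}$ maps on a neighborhood $O$ of $x_0\in H$, with $dB_l(x_0)=L_l$. There are $C,\theta>0$ such that for all small $\delta$,
\[
\int_O\prod_lf_l(B_l(x))^{c_l}\,dx\ge(1-C\delta^\theta)\,I_0\prod_l\Big(\int f_l\Big)^{c_l}
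\]
whenever, for each $l\le m^+$, the function $f_l$ vanishes outside the open ball of radius $\delta$ around $B_l(x_0)$.
\end{corollary}

\begin{proof}
Let $U_\delta\subset H_1\times\cdots\times H_{m^+}$ be the product of these balls. Let $\Theta$ be the local inverse of $(B_1,\ldots,B_{m^+})$. It is $C^{1,1}$, and $|\det d\Theta|\ge(1-C\delta)|\det L_+|^{-1}$ on $U_\delta$. So the left-hand side is at least $(1-C\delta)|\det L_+|^{-1}\int g_0$, where
\[
g_0(z)=\mathbf 1_{U_\delta}(z)\prod_{l\le m^+}f_l(z_l)^{c_l}\prod_{l>m^+}f_l\big(B_l(\Theta(z))\big)^{c_l}.
\]
We may assume that $\int g_0<\infty$.

Consider the forward-reverse datum with $E_l=H_l$ and exponents $c_l$ for $l\le m^+$. Its maps are the identity, with exponent $1$, and the maps $B_l\circ\Theta$ for $l>m^+$, with exponents $-c_l$. Condition \eqref{eq:scaling} holds. Let $\tilde L$ be its differential at the center of $U_\delta$. Applying the definition of $I_0$ to Gaussian test functions gives $\FR(\tilde L)\le(I_0|\det L_+|)^{-1}$. The functions $(f_l)_{l\le m^+}$ on one side, and $g_0$ and $(f_l)_{l>m^+}$ on the other, satisfy the hypothesis in \eqref{eq:FR}. Corollary~\ref{cor:local} now yields
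\[
\int g_0\ge(1+C\delta^\theta)^{-1}I_0|\det L_+|\prod_l\Big(\int f_l\Big)^{c_l}.\qedhere
\]
\end{proof}

\subsection{Reverse Young inequality on Lie groups}
Let $p,q,r\in(0,1)$ satisfy $1/p+1/q=1+1/r$. Brascamp and Lieb \cite{BL} proved that for non-negative functions on $\R^n$,
\[
\|f*g\|_r\ge Y^n\|f\|_p\|g\|_q,\qquad Y=\frac{C_pC_q}{C_r},\quad C_t^2=\frac{t^{1/t}}{|t'|^{1/t'}},
\]
where $1/t+1/t'=1$, and that Gaussian functions give equality. For exponents above one, the local constant on a Lie group was studied in \cite{CMMP} and shown to be the Euclidean one in \cite{BBBCF}. Here is the corresponding result below one.

\begin{corollary}
Let $G$ be a Lie group of dimension $n$, with a left Haar measure $\mu$. Let $Y(\delta)$ be the infimum of $\|f*g\|_r/(\|f\|_p\|g\|_q)$ over non-zero, non-negative $f\in L^p$ and $g\in L^q$ supported in $\exp\{|x|<\delta\}$. Then $\lim_{\delta\to0}Y(\delta)=Y^n$.
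\end{corollary}

\begin{proof}
The ratio does not depend on the normalization of $\mu$. We work in exponential coordinates, in which $\mu$ may be assumed to have density $1+O(|x|)$. Consider the three maps $x$, $y$ and $\log(\exp x\exp y)$, with exponents $1/p$, $1/q$ and $1/r'<0$. Their differentials at the origin are $x$, $y$ and $x+y$. The Euclidean inequality and the reverse H\"older inequality give $I_0\ge Y^n$.

By monotone convergence we may take $f$ and $g$ bounded. Let $u=f*g$ and $v=u^r+\varepsilon e^{-|\cdot|^2}$. Corollary~\ref{cor:inverse}, applied to $f^p$, $g^q$ and $v$, gives
\[
\int u^r\,d\mu\ge\int u\,v^{1/r'}d\mu=\iint f(x)g(y)v(xy)^{1/r'}d\mu(x)\,d\mu(y)\ge(1-C\delta^\theta)Y^n\|f\|_p\|g\|_q\Big(\int v\Big)^{1/r'}.
\]
Letting $\varepsilon\to0$, we obtain $Y(\delta)\ge(1-C'\delta^\theta)Y^n$.

Conversely, let $f,g$ be continuous with compact support on the Lie algebra, and set $f_t(\exp x)=f(x/t)$ and $g_t(\exp x)=g(x/t)$. As $t\to0$, the functions $z\mapsto t^{-n}(f_t*g_t)(\exp tz)$ have uniformly bounded supports and converge uniformly to the Euclidean convolution $f*g$. So $Y(\delta)$ is at most the Euclidean ratio of $f$ and $g$. Truncated Gaussian functions show that $Y(\delta)\le Y^n$.
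\end{proof}

\subsection{Finiteness on compact manifolds}
Let $X_1,\ldots,X_k$ be compact manifolds without boundary, and let $Z_1,\ldots,Z_m$ be manifolds. Assume that all of them carry smooth positive densities, and that their dimensions satisfy \eqref{eq:scaling}. For $C^2$ maps $B_j\colon X=\prod_iX_i\to Z_j$, define $\FR(B,X)$ by \eqref{eq:FR}.

\begin{corollary}
The constant $\FR(B,X)$ is finite if and only if $dB(x)$ satisfies the dimension condition \eqref{eq:dim} at every point $x\in X$.
\end{corollary}

\begin{proof}
In charts, the densities are locally bounded above and below. Necessity thus follows from Lemma~\ref{lem:lower} and Theorem~\ref{th:linear}. Conversely, Corollary~\ref{cor:local} and compactness provide a finite cover of $X$ by open products on which the constant is finite. By Lebesgue's covering lemma, each $X_i$ has a finite Borel partition such that every product of pieces lies in a member of this cover. Restricting each $f_i$ to the piece where its integral is largest changes $(\int f)^c$ by a bounded factor, and this reduces the claim to a local inequality.
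\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} S.~Alesker, S.~Dar and V.~Milman, \emph{A remarkable measure preserving diffeomorphism between two convex bodies in $\R^n$}, Geom. Dedicata \textbf{74} (1999).

\bibitem{Barthe} F.~Barthe, \emph{On a reverse form of the Brascamp-Lieb inequality}, Invent. Math. \textbf{134} (1998).

\bibitem{BW} F.~Barthe and P.~Wolff, \emph{Positive Gaussian kernels also have Gaussian minimizers}, Mem. Amer. Math. Soc. \textbf{276} (2022). Numbering refers to the arXiv version of May 2018.

\bibitem{BHT} I.~Bejenaru, S.~Herr and D.~Tataru, \emph{A convolution estimate for two-dimensional hypersurfaces}, Rev. Mat. Iberoam. \textbf{26} (2010).

\bibitem{BBBCF} J.~Bennett, N.~Bez, S.~Buschenhenke, M.~G. Cowling and T.~C. Flock, \emph{On the nonlinear Brascamp-Lieb inequality}, Duke Math. J. \textbf{169} (2020); arXiv:1811.11052.

\bibitem{BBCF} J.~Bennett, N.~Bez, M.~G. Cowling and T.~C. Flock, \emph{Behaviour of the Brascamp-Lieb constant}, Bull. Lond. Math. Soc. \textbf{49} (2017).

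\bibitem{BBFL} J.~Bennett, N.~Bez, T.~C. Flock and S.~Lee, \emph{Stability of the Brascamp-Lieb constant and applications}, Amer. J. Math. \textbf{140} (2018).

\bibitem{BBG} J.~Bennett, N.~Bez and S.~Guti\'errez, \emph{Global nonlinear Brascamp-Lieb inequalities}, J. Geom. Anal. \textbf{23} (2013).

\bibitem{BCW} J.~Bennett, A.~Carbery and J.~Wright, \emph{A non-linear generalisation of the Loomis-Whitney inequality and applications}, Math. Res. Lett. \textbf{12} (2005).

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. \textbf{20} (1976).

\bibitem{Caffarelli} L.~A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem{CDP} W.-K. Chen, N.~Dafnis and G.~Paouris, \emph{Improved H\"older and reverse H\"older inequalities for Gaussian random vectors}, Adv. Math. \textbf{280} (2015).

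\bibitem{Clarke} F.~H. Clarke, \emph{Optimization and nonsmooth analysis}, Wiley, 1983.

\bibitem{CMS} D.~Cordero-Erausquin, R.~J. McCann and M.~Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001).

\bibitem{CL} T.~A. Courtade and J.~Liu, \emph{Euclidean forward-reverse Brascamp-Lieb inequalities: finiteness, structure and extremals}, J. Geom. Anal. \textbf{31} (2021); arXiv:1907.12723.

\bibitem{CMMP} M.~G. Cowling, A.~Martini, D.~M\"uller and J.~Parcet, \emph{The Hausdorff-Young inequality on Lie groups}, Math. Ann. \textbf{375} (2019).

\bibitem{Duncan} J.~Duncan, \emph{An algebraic Brascamp-Lieb inequality}, J. Geom. Anal. \textbf{31} (2021); arXiv:2001.03141.

\bibitem{Lieb} E.~H. Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. \textbf{102} (1990).

\bibitem{LCCV} J.~Liu, T.~A. Courtade, P.~W. Cuff and S.~Verd\'u, \emph{A forward-reverse Brascamp-Lieb inequality: entropic duality and Gaussian optimality}, Entropy \textbf{20} (2018).

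\bibitem{Machado} S.~Machado, \emph{Minimal doubling for small subsets in compact Lie groups}, preprint, 2024.

\bibitem{Rockafellar} R.~T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{VZ} L.~Vesel\'y and L.~Zaj\'i\v{c}ek, \emph{Delta-convex mappings between Banach spaces and applications}, Dissertationes Math. \textbf{289} (1989).

\bibitem{Zhang} R.~Zhang, \emph{The endpoint perturbed Brascamp-Lieb inequalities with examples}, Anal. PDE \textbf{11} (2018).

\end{thebibliography}

\end{document}
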